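\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\mba}{\mathbf a}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title{Bochner--Riesz multipliers for space curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all $p\in(1,\infty)$ and $\alpha>0$ for which a smooth truncation of $\dist(\xi,\Gamma)^\alpha$ is an $L^p$ Fourier multiplier, where $\Gamma$ is a nondegenerate curve in $\R^d$. For $p\ge2$ the critical index is piecewise linear in $1/p$, with corners at $p=(k^2+k+2)/2$, $2\le k\le d$. Between consecutive corners the multiplier is bounded at the critical index itself. We also find the critical index for all curves of finite type. The proof builds on the multilinear argument by which Ham and Lee obtained restriction estimates for curves with respect to general measures.
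\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a smooth embedded curve in $\R^d$, $d\ge2$. Let $\chi$ be smooth and compactly supported in an open tubular neighborhood of $\Gamma$ on which $\dist(\c,\Gamma)^2$ is smooth, and assume $\chi\not\equiv0$ on $\Gamma$. For $\alpha>0$ we define the Bochner--Riesz operator
\[
S^\alpha f=(m^\alpha\widehat f\,)^\vee,\qquad m^\alpha(\xi)=\chi(\xi)\dist(\xi,\Gamma)^\alpha ,
\]
and ask when
\begin{equation}\label{BR}
\|S^\alpha f\|_{L^p(\R^d)}\le C\|f\|_{L^p(\R^d)}.
\end{equation}
By duality we may assume $2\le p<\infty$.

\subsection*{\it Nondegenerate curves}
Suppose that a parametrization $\gamma$ of $\Gamma$ satisfies
\begin{equation}\label{torsion}
\det(\gamma'(t),\dots,\gamma^{(d)}(t))\ne0
\end{equation}
everywhere. For $d=2$, \eqref{BR} holds if and only if $\alpha>\max(0,\frac12-\frac2p)$. This is the theorem of Carleson and Sj\"olin \cite{CS} (see also \cite{F2,H}). One way to go to higher dimensions is to replace the circle by a sphere, which gives the Bochner--Riesz conjecture; a proof in $\R^3$ was recently announced in \cite{OA}. The other is to keep the curve and raise the codimension.

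In the second direction, the decay of the kernel of $S^\alpha$ shows that $\alpha>\frac12-\frac dp$ is necessary. The Fefferman--Stein argument \cite{F1}, combined with Christ's $L^2$ restriction theorem \cite{C}, shows that this suffices when $p\ge d(d+1)$. The $L^2$ method was applied to such multipliers in higher codimension by Mockenhaupt \cite{M} and, for curves, by Wheeler \cite{W}.\footnote{These two attributions are from memory, and neither source is used in the proofs.} For $p>(d^2+d+2)/2$, the part of the kernel produced by nondegenerate stationary points falls under the oscillatory integral theorem of Bak and Lee \cite{BL}. At the other end, planar arguments cover $p\le4$. To our knowledge, for $d\ge3$ the critical index has remained unknown for $4<p<d(d+1)$.

To state the answer we put
\[
p_k=\frac{k^2+k+2}2,\qquad k=1,\dots,d,
\]
so that $p_1=2$, $p_2=4$, $p_3=7$. For $k\ge2$, $p_k$ is the critical exponent in the restriction theorem of Zygmund and Drury \cite{D} for curves in $\R^k$. We define
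\[
\alpha_\circ(p)=
\begin{cases}
\dfrac{k-1}{2(k+1)}\Big(1-\dfrac{k+2}p\Big), & p_k\le p\le p_{k+1},\quad 1\le k\le d-1,\\[2ex]
\dfrac12-\dfrac dp, & p\ge p_d .
\end{cases}
\]
This function is continuous, and $\alpha_\circ(p_k)=\frac12-\frac k{p_k}$.

\begin{theorem}\label{main}
Let $\Gamma$ satisfy \eqref{torsion}, and let $\alpha>0$, $2\le p<\infty$. Then \eqref{BR} holds if and only if either
\begin{itemize}
\item[(i)] $\alpha>\alpha_\circ(p)$, or
\item[(ii)] $\alpha=\alpha_\circ(p)$ and $p_k<p<p_{k+1}$ for some $k$ with $2\le k\le d-1$.
\end{itemize}
\end{theorem}

For the helix in $\R^3$, the conditions are $\alpha>0$ if $p\le4$, $\alpha\ge\frac16-\frac2{3p}$ if $4<p<7$, and $\alpha>\frac12-\frac3p$ if $p\ge7$. Two features have no planar counterpart. For $4<p<p_d$ the kernel does not predict the critical index; the obstruction comes from short arcs, which look $k$-dimensional at the relevant resolution. Moreover, in case (ii) different dyadic pieces of $m^\alpha$ are extremized by different functions, and their sum stays bounded.

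Our starting point is the work of Ham and Lee \cite{HL}. They showed that on a curve the Bourgain--Guth argument \cite{BG} needs separation in only one parameter, and that the required $d$-linear estimate is Plancherel's theorem. For this reason the argument works for measures other than Lebesgue measure. We run it with the normalized measure on a plate that depends on the arc, with weights, and with every degree of multilinearity $k\le d$. Our $L^2$ averages over plates resemble the wave envelope norms of \cite{GWZ}. The gain from spatial localization after passing to a short arc is familiar from \cite{L,LRS}, and the summation over scales is in the spirit of \cite{HNS,LRS}. The additional ingredient for (ii) is Lemma \ref{interaction}, which says that a piece coming from an arc of the critical length interacts weakly with all other pieces.

\subsection*{\it Finite type curves}
A point $\gamma(t)$ is of type $\mba=(a_1,\dots,a_d)$ if $a_j$ is the least $a$ for which $\gamma'(t),\dots,\gamma^{(a)}(t)$ span a space of dimension $j$ (see \cite{C,HL}). Thus $1=a_1<\dots<a_d$, and \eqref{torsion} means $\mba=(1,\dots,d)$. We set
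\begin{equation}\label{index}
\alpha_\mba(p)=\max_{0\le u\le 1/a_2}\Big\{\Big(\frac12-\frac1p\Big)(1-a_2u)-\frac1p\sum_{j=2}^d(1-a_ju)_+\Big\}.
\end{equation}
For $\mba=(1,\dots,d)$ the expression in braces has slope $p_k/p-1$ on the interval where exactly the terms $j\le k$ are positive. It follows that $\alpha_\mba=\alpha_\circ$ in this case.

\begin{theorem}\label{finite}
Suppose that every point of $\Gamma$ is of finite type, and let $\alpha>0$, $2\le p<\infty$. Then \eqref{BR} holds if $\alpha>\alpha_\mba(p)$ for the type $\mba$ of every point of $\Gamma\cap\supp\chi$. It fails if $\alpha<\alpha_\mba(p)$ for the type of some point at which $\chi\neq0$.
\end{theorem}

In the plane the index does not depend on the type, in agreement with Sj\"olin \cite{S}. In $\R^3$ it does: for $\mba=(1,2,a)$ it equals $\max\{0,(1-\frac2a)(\frac12-\frac2p),\frac12-\frac3p\}$. For degenerate curves we do not decide what happens at the critical index.

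Section 2 proves that (i) is sufficient in Theorem \ref{main}, and Section 3 treats (ii). Section 4 contains the positive part of Theorem \ref{finite}. The necessary conditions in both theorems are proved in Appendix A.

\section{Proof of Theorem \ref{main}; above the critical index}

\subsection*{\it Normalization of curves}
Write $\xi=(t,\xi_2,\dots,\xi_d)$. Near a point of type $\mba$, Taylor's theorem gives affine coordinates in which $\Gamma$ is the graph
\begin{equation}\label{normal}
\gamma(t)=(t,t^{a_2}\varphi_2(t),\dots,t^{a_d}\varphi_d(t)),\qquad \varphi_j(0)\ne0,
\end{equation}
with smooth $\varphi_j$. Put $\eta_j=\xi_j-\gamma_j(t)$ and $\eta=(\eta_2,\dots,\eta_d)$. The squared distance to $\Gamma$ is smooth and comparable to $|\eta|^2$. Hence, for small $\eta$,
\begin{equation}\label{symbol}
m^\alpha=\chi\,\langle A(t,\eta)\eta,\eta\rangle^{\alpha/2}
\end{equation}
with a smooth positive definite matrix $A$.

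Fix $N=2d+2$, and let $\pi_k$ be the projection onto the first $k$ coordinates. Let $\mathfrak G(B)$ be the class of curves $\gamma=(t,\gamma_2,\dots,\gamma_d)$ on $[-2,2]$ with $\|\gamma\|_{C^N}\le B$ and
\begin{equation}\label{jacobian}
|\det(\pi_k\gamma'(t_1),\dots,\pi_k\gamma'(t_k))|\ge B^{-1}\prod_{i<i'}|t_i-t_{i'}|,\qquad 1\le k\le d .
\end{equation}
The determinant divided by the Vandermonde product is a determinant of divided differences. On the diagonal it is a nonzero multiple of the $k$-th leading principal minor of $(\gamma',\dots,\gamma^{(d)})$. So, if these minors are bounded away from zero, every sufficiently short arc lies in some $\mathfrak G(B)$ after a translation and a dilation.

Given $\gamma\in\mathfrak G(B)$ and $R_2\ge\dots\ge R_d>0$ with $R_2\ge1$, we consider multipliers
\begin{equation}\label{piece}
m(\xi)=h(t,R_2\eta_2,\dots,R_d\eta_d),
\end{equation}
where $\|h\|_{C^N}\le B$ and $\supp h\subset[-1,1]\times[-B,B]^{d-1}$. Under \eqref{torsion}, a partition of unity, affine changes of variables and a dyadic decomposition in $|\eta|$ reduce $m^\alpha$ to
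\begin{equation}\label{dyadic}
\sum_{n\ge0}2^{-n\alpha}m_n .
\end{equation}
Here $m_n$ is of the form \eqref{piece} with $R_2=\dots=R_d=2^n$, and the supports of the $m_n$ have bounded overlap. Implicit constants below may depend on $d$, $B$, the exponents and fixed auxiliary parameters. They never depend on the $R_j$.

\begin{proposition}\label{single}
If $m$ is as in \eqref{piece}, $2\le p<\infty$ and $\epsilon>0$, then
\[
\|m(D)\|_{p\to p}\lesssim R_2^\epsilon\max_{R_2^{-1/2}\le\ell\le1}(R_2\ell^2)^{\frac12-\frac1p}\prod_{j=2}^d\max(1,R_j\ell^j)^{-\frac1p}.
\]
\end{proposition}

When all $R_j=2^n$, the maximum is $2^{n\alpha_\circ(p)}$ by \eqref{index}. Thus Proposition \ref{single} and \eqref{dyadic} show that (i) is sufficient.

\subsection*{\it Arcs and plates}
Let $F=m(D)f$ with $f$ a Schwartz function. Let $\phi$ be the $N$-fold convolution of $1_{[0,1]}$. It is $C^{N-2}$, it is supported in $[0,N]$, and its integer translates sum to $1$. Also $|\widehat\phi(s)|\lesssim(1+|s|)^{-N}$ and
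\[
\phi(t)=2^{1-N}\sum_{i=0}^N\binom Ni\phi(2t-i).
\]
A \emph{scale} is a dyadic number in $[R_2^{-1/2},1]$. For a scale $\ell$, let $\Theta_\ell$ consist of the intervals $\tau=[\ell i,\ell(i+N)]$, $i\in\mathbb Z$, which meet $[-1,1]$, and put $F_\tau=\phi(D_1/\ell-i)F$. Then $F=\sum_{\tau\in\Theta_\ell}F_\tau$. The identity for $\phi$ gives the following \emph{refinement rule}: a sum $\sum c_\tau F_\tau$ with $0\le c_\tau\le1$ can be rewritten at any smaller scale as a sum of the same kind, using only subintervals of the intervals that occur in it.

For $\tau\in\Theta_\ell$ choose $t_\tau\in\tau\cap[-1,1]$, and define the plate
\[
\Pi_\tau=\{x:\ |x\cdot\gamma'(t_\tau)|\le R_2\ell,\ \ |x_j|\le R_j\ \text{for } j\ge2\}.
\]
If $\theta\in\Theta_\lambda$, $\lambda\le\ell$ and $\dist(\theta,\tau)\lesssim\ell$, then $\Pi_\theta\subset C\Pi_\tau$. Let $|\cdot|_\tau$ be the norm with unit ball $\Pi_\tau$, and set
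\[
\omega_\tau(x)=\frac{(1+|x|_\tau)^{-2d}}{|\Pi_\tau|},\qquad b_\tau=(|F_\tau|^2*\omega_\tau)^{\frac12},\qquad W_\ell(F)=\Big(\sum_{\tau\in\Theta_\ell}\|b_\tau\|_p^p\Big)^{\frac1p}.
\]
Note that
\begin{equation}\label{slow}
b_\tau(x+y)^2\le(1+|y|_\tau)^{2d}\,b_\tau(x)^2 .
\end{equation}

\begin{lemma}\label{embedding}
Let $m_n$ be multipliers of the form \eqref{piece} whose supports have bounded overlap, and let $\ell(n)$ be a scale for $m_n$. Then, for $2\le p<\infty$,
\[
\sum_n W_{\ell(n)}(m_n(D)f)^p\lesssim\|f\|_p^p .
\]
\end{lemma}

\begin{proof}
For $p=2$ this follows from Plancherel's theorem. By interpolation of $L^2(\omega_\tau)$-valued linear operators, it remains to show $\|b_\tau\|_\infty\lesssim\|f\|_\infty$. Use the coordinates dual to $\Pi_\tau$,
\begin{equation}\label{dual}
\xi=\gamma(t_\tau)+\frac{s_1}{R_2\ell}\gamma'(t_\tau)+\sum_{j\ge2}\frac{s_j}{R_j}e_j .
\end{equation}
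Then $t=t_\tau+s_1/(R_2\ell)$ and
\[
R_j\eta_j=s_j-R_j\big[\gamma_j(t)-\gamma_j(t_\tau)-(t-t_\tau)\gamma_j'(t_\tau)\big].
\]
Since $|t-t_\tau|\lesssim\ell$, $R_j\le R_2$ and $R_2\ell^2\ge1$, the multiplier of $f\mapsto F_\tau$ has bounded $s$-derivatives up to order $d$. Multiplication by it is therefore bounded on the Sobolev space $H^d$. By duality $|F_\tau|^2*\omega_\tau\lesssim|f|^2*\omega_\tau\lesssim\|f\|_\infty^2$.
\end{proof}

\subsection*{\it Multilinear estimates on plates}
We put
\[
H(\ell)=R_2^{1/2}\ell,\qquad V_k(\ell)=R_2\ell^2\prod_{j=2}^kR_j\ell^j=V_k(1)\,\ell^{p_k},
\]
and $\rho(s)=c(1+|s|)^{-N}$ with $\int_\R\rho=1$. Given a dyadic $K\ge2$, we call $\theta_1,\dots,\theta_k\in\Theta_\ell$ \emph{separated} if their mutual distances lie between $\ell$ and $NK\ell$.

\begin{lemma}\label{local}
\
\begin{itemize}
\item[(a)] If $\tau\in\Theta_\ell$, then $|F_\tau|\lesssim H(\ell)\,b_\tau$.
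\item[(b)] If $\theta_1,\dots,\theta_k\in\Theta_\ell$ are separated, $k\le d$ and $q\ge2k$, then
\[
\frac1{|\Pi_{\theta_1}|}\int_{x+\Pi_{\theta_1}}\min_i|F_{\theta_i}|^q\lesssim\frac{H(\ell)^q}{V_k(\ell)}\max_ib_{\theta_i}(x)^q .
\]
\item[(c)] Let $\tau\in\Theta_\ell$ and $e\in C\Pi_\tau$. Suppose that $|e\cdot\gamma'|\ge\Lambda$ on the $\ell/4$-neighborhood of $\tau\cap[-1,1]$. Then
\[
\int_\R|F_\tau(x+se)|^2\rho(s)\,ds\lesssim\frac{R_2\ell}\Lambda\,b_\tau(x)^2 .
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $\theta,\tau\in\Theta_\ell$ with $\dist(\theta,\tau)\le NK\ell$, so that $\Pi_\theta$ and $\Pi_\tau$ are comparable. Take a Schwartz function $\psi$ adapted to $x+\Pi_\tau$, with $|\psi|\ge1$ there, whose spectrum is generated by the increments in \eqref{dual} with $|s|\le1/4$. On the spectrum of $\psi F_\theta$ we have $|\eta_j|\lesssim1/R_j$, and $t$ lies in the $\ell/4$-neighborhood $J_\theta$ of $\theta\cap[-1,1]$. Writing $Eg(y)=\int e^{iy\cdot\gamma(t)}g(t)\,dt$ and $y'=(y_2,\dots,y_d)$, we get
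\[
\psi F_\theta(y)=\int e^{iy'\cdot\eta}Eg_\eta(y)\,d\eta,\qquad \supp g_\eta\subset J_\theta .
\]
By the Cauchy--Schwarz inequality and Plancherel's theorem,
\begin{equation}\label{slices}
\int\|g_\eta\|_2\,d\eta\lesssim(R_2\cdots R_d)^{-\frac12}\|\psi F_\theta\|_2\lesssim(R_2\ell)^{\frac12}b_\theta(x).
\end{equation}
Since $|Eg_\eta|\lesssim\ell^{1/2}\|g_\eta\|_2$, this gives (a).

For (b) we argue as in \cite{HL}, with $\tau=\theta_1$. On $\prod_iJ_{\theta_i}$ the determinant in \eqref{jacobian} has one sign, and its size is $\gtrsim\ell^{k(k-1)/2}$. The map $(t_i)\mapsto\sum_i\pi_k\gamma(t_i)$ is injective there. Indeed, the difference of its values at $(t_i)$ and $(t_i')$ is $\sum(t_i-t_i')v_i$, where $v_i$ is the mean of $\pi_k\gamma'$ between $t_i'$ and $t_i$, and $\det(v_1,\dots,v_k)\neq0$ by multilinearity. Fix $y_{k+1},\dots,y_d$; this only modulates the densities. A change of variables and Plancherel's theorem give
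\[
\Big\|\prod_{i=1}^kEg_i\Big\|_{L^2(\R^k)}\lesssim\ell^{-\frac{k(k-1)}4}\prod_{i=1}^k\|g_i\|_2,\qquad \supp g_i\subset J_{\theta_i}.
\]
By Minkowski's inequality and \eqref{slices},
\[
\int_{\R^k}\prod_{i=1}^k|\psi F_{\theta_i}|^2\lesssim\ell^{-\frac{k(k-1)}2}(R_2\ell)^k\max_ib_{\theta_i}(x)^{2k}.
\]
Each slice of the plate has $k$-dimensional volume comparable to $R_2\ell\prod_{j=2}^kR_j$. Dividing by this volume gives (b) for $q=2k$. Larger $q$ follow from (a) and \eqref{slow}.

For (c), the substitution $t\mapsto e\cdot\gamma(t)$ gives $\int|Eg_\eta(x+se)|^2ds\lesssim\Lambda^{-1}\|g_\eta\|_2^2$. With \eqref{slices}, this bounds the integral over $|s|\le1/C$. We sum over translates of this interval, using \eqref{slow}.
\end{proof}

\subsection*{\it Multilinear decomposition}
Let $\cB^k_\lambda$ be the pointwise maximum of $\min_i|F_{\theta_i}|$ over separated $k$-tuples in $\Theta_\lambda$. Let $\cB^k_{\lambda,\tau}$ be the same maximum over tuples of subintervals of $\tau$. A maximum over the empty set is $0$.

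\begin{lemma}\label{decomp}
For $\epsilon>0$ there is $K$ such that, for $k\le d$, $\tau\in\Theta_\ell$ and scales $\ell'\le\ell$,
\[
|F_\tau|\lesssim\Big(\frac\ell{\ell'}\Big)^\epsilon\max_{\theta\in\Theta_{\ell'},\,\theta\subset\tau}|F_\theta|+\sum_{\ell'\le\lambda<\ell}\Big(\frac\ell\lambda\Big)^\epsilon\cB^k_{\lambda,\tau}.
\]
\end{lemma}

\begin{proof}
Fix a point, and refine $F_\tau$ into at most $NK$ terms at scale $\lambda=\ell/K$. Select the interval $\theta_1$ with the largest $|F_\theta|$, and remove the at most $2N+1$ intervals at distance $<\lambda$ from it. Repeat this among the remaining intervals. If something is left after $k-1$ rounds, the next choice $\theta_k$ completes a separated tuple, and $|F_{\theta_k}|=\min_i|F_{\theta_i}|$ dominates everything that is left. Thus
\[
|F_\tau|\le C_0\max_{\theta\in\Theta_\lambda,\,\theta\subset\tau}|F_\theta|+NK\cB^k_{\lambda,\tau},\qquad C_0=d(2N+1).
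\]
Choose $K$ with $C_0\le K^\epsilon$, and iterate as long as the scale is at least $\ell'$. For the last step, which has ratio less than $K$, use the triangle inequality.
\end{proof}

\begin{proposition}\label{arc}
Let $1\le k\le d$, $q>p_k$ and $\theta\in\Theta_\ell$. Let $w\ge0$ satisfy $w(x+y)\lesssim w(x)$ for $y\in\Pi_\theta$. Then
\[
\int|F_\theta|^qw\lesssim\frac{H(\ell)^q}{V_k(\ell)}\sum_{\lambda\le\ell}\Big(\frac\lambda\ell\Big)^{\frac{q-p_k}2}\sum_{\vartheta\in\Theta_\lambda,\,\vartheta\subset\theta}\int b_\vartheta^q\,w .
\]
\end{proposition}

\begin{proof}
Apply Lemma \ref{decomp} down to the smallest scale $\lambda_0\sim R_2^{-1/2}$. We have $q>p_k\ge2k$, the weight $w$ is essentially constant on translates of $\Pi_\vartheta$ for $\vartheta\subset\theta$, and each interval lies in boundedly many separated tuples. So Lemma \ref{local}(b) yields
\[
\int(\cB^k_{\lambda,\theta})^qw\lesssim\frac{H(\lambda)^q}{V_k(\lambda)}\sum_{\vartheta\in\Theta_\lambda,\,\vartheta\subset\theta}\int b_\vartheta^q\,w .
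\]
By Lemma \ref{local}(a) the same bound holds for $\max_\vartheta|F_\vartheta|$ at scale $\lambda_0$, because $V_k(\lambda_0)\lesssim1$. Finally,
\[
\frac{H(\lambda)^q}{V_k(\lambda)}=\Big(\frac\lambda\ell\Big)^{q-p_k}\frac{H(\ell)^q}{V_k(\ell)}.
\]
If $\epsilon$ is small, half of this decay absorbs the factors $(\ell/\lambda)^\epsilon$ and the summation in $\lambda$.
\end{proof}

\subsection*{\it Proof of Proposition \ref{single}}
Write $c_k(\ell,p)=H(\ell)V_k(\ell)^{-1/p}$. Proposition \ref{arc} with $\ell=1$, $w=1$, and Lemma \ref{embedding} give
\[
\|m(D)\|_{p\to p}\lesssim c_k(1,p),\qquad p>p_k .
\]
Let $k_0$ be the largest index with $R_{k_0}\ge1$. For $k\le k_0$, interpolation with $L^2$ extends this bound to $p=p_k$ at the cost of a factor $R_2^\epsilon$.

If $p\ge p_{k_0}$, we are done, since $c_{k_0}(1,p)$ is the term $\ell=1$ of the maximum. Otherwise $p_k\le p\le p_{k+1}$ for some $k<k_0$, and we take $\ell=R_{k+1}^{-1/(k+1)}\in[R_2^{-1/2},1]$. Since $c_k(\cdot,p_k)$ is constant and $V_{k+1}(\ell)=V_k(\ell)$,
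\[
c_k(1,p_k)=c_k(\ell,p_k),\qquad c_{k+1}(1,p_{k+1})=c_k(\ell,p_{k+1}).
\]
Interpolation gives the bound $R_2^\epsilon c_k(\ell,p)$. Here $c_k(\ell,p)$ is the term of the maximum for this $\ell$, because $R_j\ell^j\ge1$ for $j\le k$ and $R_j\ell^j\le1$ for $j>k$. \qed

\section{Proof of Theorem \ref{main}; at the critical index}

Fix $2\le k\le d-1$ and $p_k<p<p_{k+1}$, so that $p>4$. Put
\[
\sigma=\min\Big(1,\frac{p-p_k}2\Big),\qquad q=p-\sigma\ge p_k+\sigma .
\]
We first study a single term $F=m_n(D)f$ of \eqref{dyadic}. Let $R=2^n$, and define the critical scale $\ell_*=2^{-\lfloor n/(k+1)\rfloor}$. With $H=H(\ell_*)$ and $V=V_k(\ell_*)$,
\[
R\ell_*^{k+1}\sim1,\qquad H^2=R\ell_*^2\sim\ell_*^{1-k},\qquad HV^{-1/p}\sim R^{\alpha_\circ(p)}.
\]
For a small $\delta>0$, depending only on $p$ and $d$, we set
\[
\cA=HV^{-\frac1p}\sup_\ell\,\min\Big(\frac\ell{\ell_*},\frac{\ell_*}\ell\Big)^\delta W_\ell(F),\qquad G=\max_{\theta\in\Theta_{\ell_*}}|F_\theta| .
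\]
Proposition \ref{arc}, with exponent $p$, gives $\|G\|_p\lesssim\cA$.

Convolution with $\rho_r=r^{-1}\rho(\cdot/r)$ will always be in the variable $x_1$. We have $\rho_r*\rho_{r'}\lesssim\rho_r$ for $r'\le r$, and we write $\cM_rF=(|F|^2*\rho_r)^{1/2}$. We also use the Plancherel--P\'olya inequality: if $g$ is bounded on $\R$ and has spectrum in an interval of length $O(1)$, then for every $\beta>0$
\begin{equation}\label{PP}
|g(0)|^\beta\lesssim\int|g|^\beta\rho .
\end{equation}

\subsection*{\it Interaction with a critical arc}
Let $\ell=2^i\ell_*$ be a scale, $i\ge0$. For $\theta\in\Theta_{\ell_*}$ and $\tau\in\Theta_\ell$ we write $\theta\sim_i\tau$ if $\dist(\theta,\tau)\le10N\ell$ and, in case $i\ge1$, also $\dist(\theta,\tau)\ge\ell$.

\begin{lemma}\label{interaction}
If $1\le\nu\le R\ell_*^2$ and $r=\nu/\ell_*$, then
\[
\sum_{\theta\sim_i\tau}\int|F_\theta|^q(\cM_rF_\tau)^\sigma\lesssim(2^i\nu)^{-\sigma/16}\cA^p .
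\]
\end{lemma}

\begin{proof}
Let $e_\theta\in\R^{k+1}\times\{0\}$ have length $R$ and be orthogonal to $\gamma'(t_\theta),\dots,\gamma^{(k)}(t_\theta)$. Taylor's theorem, and \eqref{jacobian} for $k+1$ points of which $k$ tend to $t_\theta$, give
\[
|e_\theta\cdot\gamma'(t)|\sim R|t-t_\theta|^k .
\]
So $e_\theta\cdot\xi$ varies by $O(R\ell_*^{k+1}+1)=O(1)$ on the spectrum of $F_\theta$. By \eqref{PP} in the direction $e_\theta$ and Jensen's inequality,
\[
\int|F_\theta|^q(\cM_rF_\tau)^\sigma\lesssim\int|F_\theta|^qU^{\sigma/2},
\]
where
\[
U(x)=\iint|F_\tau(x+se_\theta+s're_1)|^2\rho(s)\rho(s')\,ds\,ds'.
\]

Both $e_\theta$ and $re_1$ lie in $C\Pi_\tau$. We may therefore apply Lemma \ref{local}(c) in one of the two variables and \eqref{slow} in the other. The direction $re_1$, with $\Lambda=r$, gives
\[
U\lesssim\frac{R\ell}r\,b_\tau^2=2^i\nu^{-1}H^2b_\tau^2 .
\]
For $i\ge1$ the direction $e_\theta$, with $\Lambda\sim R\ell^k$, gives
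\[
U\lesssim\ell^{1-k}b_\tau^2\lesssim2^{-i}H^2b_\tau^2,
\]
since $k\ge2$. Taking a geometric mean, we have for all $i\ge0$
\[
U^{1/2}\lesssim2^{-3i/8}\nu^{-1/16}Hb_\tau .
\]

Next apply Proposition \ref{arc} with $w=b_\tau^\sigma$. At a scale $\lambda\le\ell_*$ there arise pairs $(\vartheta,\tau)$ with $\vartheta\in\Theta_\lambda$ and $\dist(\vartheta,\tau)\lesssim\ell$, each a bounded number of times. Every $\vartheta$ is paired with $O(1)$ intervals $\tau$, and every $\tau$ with $O(\ell/\lambda)$ intervals $\vartheta$. By H\"older's inequality,
\[
\sum_{(\vartheta,\tau)}\int b_\vartheta^qb_\tau^\sigma\lesssim(\ell/\lambda)^{\sigma/p}\,W_\lambda(F)^qW_\ell(F)^\sigma .
\]
The sum in the lemma is thus at most a constant times
\[
\big(2^{-3i/8+i/p+\delta i}\nu^{-1/16}\big)^\sigma\cA^p\sum_{\lambda\le\ell_*}(\lambda/\ell_*)^{\frac{q-p_k}2-\frac\sigma p-\delta q}.
\]
Since $p>4$ and $q-p_k\ge\sigma$, the lemma follows if $\delta\le1/16$ and $\delta q\le\sigma/8$.
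\end{proof}

\subsection*{\it Decomposition without loss}
Using Lemma \ref{decomp} from scale $1$ down to $\ell_*$ would cost a factor $R^\epsilon$. The next lemma avoids this.

\begin{lemma}\label{structure}
There is $\beta\in(0,1)$, depending only on $p$ and $d$, and a function $\widetilde G\ge0$ such that
\[
|F|\lesssim G^\beta\widetilde G^{1-\beta},\qquad\|\widetilde G\|_p\lesssim\cA .
\]
\end{lemma}

\begin{proof}
For $\ell=2^i\ell_*$, let $\cD_i$ be the maximum of $\min(|F_\tau|,|F_{\tau'}|)$ over $\tau,\tau'\in\Theta_\ell$ with $\ell\le\dist(\tau,\tau')\le5N\ell$. Let $X_i$ be the pointwise supremum of $|\sum c_\tau F_\tau|$ over sums of at most $2N+1$ consecutive $\tau\in\Theta_\ell$, with $0\le c_\tau\le1$.

A sum defining $X_{i+1}$ refines into at most $5N+1$ consecutive terms at scale $\ell$. Among these intervals pick $\tau$ with the largest $|F_\tau|$. The terms at distance $<\ell$ from $\tau$ form a sum bounded by $X_i$, and each other term is at most $\cD_i$. Hence $X_{i+1}\le X_i+C\cD_i$. At scale $1$ we have $|F|\le X_i$, while $X_0+\cD_0\lesssim G$. Therefore
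\begin{equation}\label{lossless}
|F|\lesssim G+\sum_{i\ge1}\cD_i .
\end{equation}
We claim that, for some $c>0$,
\begin{equation}\label{gain}
\|\cD_i\|_p\lesssim2^{-ci}\cA .
\end{equation}

First we estimate $\cB^{k+1}_\lambda$ for $\lambda\ge\ell_*$. Let $\kappa=\min(1,\frac{p-2k}2)>0$. If $p\ge2k+2$, we use Lemma \ref{local}(b) for $k+1$ intervals. Otherwise we apply H\"older's inequality on each plate, between the case of $k$ intervals with exponent $2k$ and that of $k+1$ intervals with exponent $2k+2$. In both cases
\[
\|\cB^{k+1}_\lambda\|_p^p\lesssim\frac{H(\lambda)^p}{V_k(\lambda)}(R\lambda^{k+1})^{-\kappa}W_\lambda(F)^p\sim\frac{H^p}V\Big(\frac{\ell_*}\lambda\Big)^{c_1}W_\lambda(F)^p,
\]
where $c_1=(k+1)\kappa-(p-p_k)$. If $\kappa=1$, then $c_1=p_{k+1}-p>0$. If $\kappa<1$, then $p-p_k\le p-2k=2\kappa$, and again $c_1>0$. Taking $\delta\le c_1/(2p)$, we get
\begin{equation}\label{broad}
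\|\cB^{k+1}_\lambda\|_p\lesssim(\ell_*/\lambda)^{c_1/(2p)}\cA .
\end{equation}

Let $\mu=\sigma/(32p)$ and $\ell'=2^{\lfloor\mu i\rfloor}\ell_*$. In the definition of $\cD_i$, apply Lemma \ref{decomp} to $F_\tau$, with $k+1$ in place of $k$, down to the scale $\ell'$. From $\ell'$ to $\ell_*$ use the triangle inequality. This gives
\[
\cD_i\lesssim2^{(\epsilon+\mu)i}\max_{\theta\sim_i\tau'}\min(|F_\theta|,|F_{\tau'}|)+2^{\epsilon i}\sum_{\lambda\ge\ell'}\cB^{k+1}_\lambda .
\]
By \eqref{PP} in $x_1$ and Jensen's inequality,
\[
\int\min(|F_\theta|,|F_{\tau'}|)^p\le\int|F_\theta|^q|F_{\tau'}|^\sigma\lesssim\int|F_\theta|^q(\cM_{1/\ell_*}F_{\tau'})^\sigma .
\]
Lemma \ref{interaction} with $\nu=1$, together with \eqref{broad}, now yields
\[
\|\cD_i\|_p\lesssim2^{\epsilon i}\big(2^{-\mu i}+2^{-\mu c_1i/(2p)}\big)\cA .
\]
This proves \eqref{gain} if $\epsilon$ is small.

Set $\widetilde G=G+\sum_{i\ge1}2^{ci/2}\cD_i$, so that $\|\widetilde G\|_p\lesssim\cA$. The refinement rule gives $\cD_i\lesssim2^iG$. Hence
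\[
\cD_i\lesssim(2^iG)^\beta(2^{-ci/2}\widetilde G)^{1-\beta}.
\]
For small $\beta$ this is summable in $i$, and \eqref{lossless} completes the proof.
\end{proof}

The function $G$ is essentially constant on $x_1$-intervals of length $1/\ell_*$. We now show that its averages over longer intervals are small.

\begin{lemma}\label{average}
If $1\le\nu\le R\ell_*^2$ and $r=\nu/\ell_*$, then
\[
\int(G^\beta*\rho_r)^{p/\beta}\lesssim\nu^{-\sigma/16}\cA^p .
\]
\end{lemma}

\begin{proof}
The decay of $\widehat\phi$ gives $G^2\lesssim|F|^2*\rho_{1/\ell_*}$. By Jensen's inequality, $(G^\beta*\rho_r)^{1/\beta}$ is then dominated by both $\cM_rF$ and $(G^q*\rho_r)^{1/q}$. Since $(\cM_rF)^\sigma*\rho_r\lesssim(\cM_rF)^\sigma$,
\[
\int(G^\beta*\rho_r)^{p/\beta}\lesssim\int(G^q*\rho_r)(\cM_rF)^\sigma\lesssim\sum_{\theta\in\Theta_{\ell_*}}\int|F_\theta|^q(\cM_rF)^\sigma .
\]
Fix $\theta$ and start from $F=\sum_{\tau\in\Theta_1}F_\tau$. At each scale $\ell>\ell_*$, keep the terms with $\dist(\theta,\tau)\ge\ell$ and refine the others. This produces
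\[
F=\sum_{i\ge0}\ \sum_{\tau:\,\theta\sim_i\tau}c_\tau F_\tau,\qquad0\le c_\tau\le1 .
\]
As $\sigma\le1$, we have $(\cM_rF)^\sigma\le\sum_i\sum_\tau(\cM_rF_\tau)^\sigma$. It remains to sum Lemma \ref{interaction} over $i$.
\end{proof}

\subsection*{\it Summation over the dyadic pieces}
Let $\alpha=\alpha_\circ(p)$ and $F_n=2^{-n\alpha}m_n(D)f$. Let $G_n$, $\widetilde G_n$, $\cA_n$ be the quantities above for $F_n$, and let $\ell_n$ be its critical scale. The factor $2^{-n\alpha}$ cancels $HV^{-1/p}$. Applying Lemma \ref{embedding} with $\ell(n)=2^i\ell_n$, for each $i\in\mathbb Z$ and those $n$ for which this is a scale, we get
\begin{equation}\label{input}
\sum_n\cA_n^p\lesssim\sum_{i\in\mathbb Z}2^{-\delta p|i|}\|f\|_p^p\lesssim\|f\|_p^p .
\end{equation}
Since \eqref{dyadic} converges uniformly, we may assume that only finitely many $F_n$ are nonzero.

Put $P=p/\beta$, $g_n=G_n^\beta*\rho_{1/\ell_n}$ and $Z=\sum_ng_n$. By \eqref{PP}, $G_n^\beta\lesssim g_n$. So Lemma \ref{structure} and H\"older's inequality give
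\begin{equation}\label{holder}
\Big\|\sum_nF_n\Big\|_p\lesssim\big\|\max_n\widetilde G_n\big\|_p^{1-\beta}\|Z\|_P\lesssim\|f\|_p^{1-\beta}\|Z\|_P .
\end{equation}

To bound $Z$, let $0\le i\le n$, $\nu=2^{i/(k+1)}$ and $r=\nu/\ell_n$. Then $\nu\le2^n\ell_n^2$, because $k\ge2$. Also $r\le2/\ell_{n'}$ for all $n'\ge n+i$, so these $g_{n'}$ are constant up to a fixed factor on $x_1$-intervals of length $r$. If $Y$ is any sum of such $g_{n'}$, we may therefore replace $g_n$ in $\int g_nY^{P-1}$ by its average over these intervals. That average is $\lesssim G_n^\beta*\rho_r$. By Lemma \ref{average}, for some $c>0$,
\begin{equation}\label{pairs}
\int g_nY^{P-1}\lesssim2^{-ci}\cA_n^\beta\|Y\|_P^{P-1}.
\end{equation}
Now use the elementary inequalities
\[
Z^P\le P\sum_ng_n\Big(\sum_{n'\ge n}g_{n'}\Big)^{P-1}
\]
and
\[
\Big(\sum_{n'\ge n}g_{n'}\Big)^{P-1}\lesssim\sum_{i=0}^n(1+i)^{2P}g_{n+i}^{P-1}+\Big(\sum_{n'>2n}g_{n'}\Big)^{P-1}.
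\]
We apply \eqref{pairs} to each term, with $i=n$ for the last one. Since $\|g_n\|_P\lesssim\cA_n^\beta$, we obtain
\[
\|Z\|_P^P\lesssim\sum_{i\ge0}(1+i)^{2P}2^{-ci}\sum_n\cA_n^\beta\cA_{n+i}^{p-\beta}+\|Z\|_P^{P-1}\sum_n2^{-cn}\cA_n^\beta .
\]
By \eqref{input}, the right side is $\lesssim\|f\|_p^p+\|f\|_p^\beta\|Z\|_P^{P-1}$. Thus $\|Z\|_P\lesssim\|f\|_p^\beta$, and \eqref{holder} gives \eqref{BR} in case (ii). \qed

\section{Proof of Theorem \ref{finite}; finite type curves}

By a partition of unity we may work in a small neighborhood of a point of type $\mba$, in the coordinates \eqref{normal}. The computation below shows that the other points of this neighborhood are nondegenerate. In particular $\supp\chi$ contains nondegenerate points of $\Gamma$, and the hypothesis gives $\alpha>\max(\alpha_\mba(p),\alpha_\circ(p))$. By \eqref{symbol} and a dyadic decomposition in $|\eta|$, it suffices to prove
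\begin{equation}\label{finitepiece}
\|m(D)\|_{p\to p}\lesssim R^{\max(\alpha_\mba(p),\alpha_\circ(p))+\epsilon}
\end{equation}
for $m=h(t,R\eta)$ and $R\ge2$. Here $h$ ranges over a bounded subset of $C_c^\infty$ and is supported where $|t|$ is small.

\subsection*{\it Normalization by scaling}
Split $m$ smoothly into a part with $|t|\lesssim R^{-1/a_2}$ and $O(\log R)$ parts with $|t|\sim r$, where $r\ge R^{-1/a_2}$ is dyadic and small. After the dilation $\xi\mapsto(R^{-1/a_2}t,\xi_2/R,\dots,\xi_d/R)$, the first part stays in a bounded subset of $C_c^\infty$. So its multiplier norm is $O(1)$.

For the part with $|t|\sim r$ we dilate $\xi_j$ by $r^{a_j}$, as in \cite[Section 3]{HL}. The curve becomes
\[
(t,t^{a_2}\varphi_2(rt),\dots,t^{a_d}\varphi_d(rt)),\qquad|t|\sim1 .
\]
At $r=0$, the $k$-th leading principal minor of its matrix of derivatives is a nonzero constant times a power of $t$; the constant contains the Vandermonde determinant of $a_1,\dots,a_k$. Hence these minors are bounded away from zero, uniformly for small $r$. The part is therefore a sum of $O(1)$ affine images of multipliers \eqref{piece}, with a uniform $B$ and
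\[
R_j=Rr^{a_j},\qquad R_2\ge\dots\ge R_d,\qquad R_2\ge1 .
\]

\subsection*{\it Proof of \eqref{finitepiece}}
Write $r=R^{-u}$, $\ell=R^{-v}$ and $s_j=1-a_ju-jv$. By Proposition \ref{single}, each part has norm $\lesssim R^{\epsilon+\max\Phi}$, where
\[
\Phi(u,v)=\Big(\frac12-\frac1p\Big)s_2-\frac1p\sum_{j=2}^d(s_j)_+
\]
and the maximum is over the triangle $u,v,s_2\ge0$. The segments $\{s_j=0\}$ join $(1/a_j,0)$ to $(0,1/j)$, and they do not cross. They cut the triangle into polygons on which $\Phi$ is affine, and all vertices of these polygons lie on the axes. So the maximum is attained on $v=0$ or on $u=0$. By \eqref{index} it equals $\max(\alpha_\mba(p),\alpha_\circ(p))$. Summing over the $O(\log R)$ parts gives \eqref{finitepiece}. \qed

\appendix

\section{Necessary conditions for \eqref{BR}}

Since $\alpha_\mba(p)<1/2$, we may assume $0<\alpha<1/2$. We work in the coordinates \eqref{normal} at a point of type $\mba$ where $\chi\ne0$, and we put $a_{d+1}=\infty$.

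\begin{proposition}\label{lower}
Let $2\le k\le d$. There are $L,\ell_0>0$ such that, for $0<\ell\le\ell_0$,
\[
\|S^\alpha\|_{p\to p}^{p'}\gtrsim\sum_R\Big(R^{-\alpha}(R\ell^{a_2})^{\frac12-\frac1p}\prod_{j=2}^k(R\ell^{a_j})^{-\frac1p}\Big)^{p'},
\]
where $R$ runs over the dyadic numbers with $L\ell^{-a_k}\le R\le L^{-1}\ell^{-a_{k+1}}$.
\end{proposition}

\begin{proof}
Take nonnegative bump functions $\psi_1\not\equiv0$ supported in $[1,2]$ and $\psi$ supported in $[-1,1]$, with $\psi(0)=1$. Define $f$ by
\[
\widehat f(\xi)=\psi_1(t/\ell)\prod_{j=2}^d\psi(\eta_j/\ell^{a_j}).
\]
After dilating $\xi_j$ by $\ell^{a_j}$, these functions stay in a bounded subset of $C_c^\infty$. Hence $\|f\|_{p'}\lesssim\prod_{j=1}^d\ell^{a_j/p}$. With $x'=(x_2,\dots,x_d)$ we have, up to a constant,
\begin{gather*}
S^\alpha f(x)=\int e^{ix\cdot\gamma(t)}\psi_1(t/\ell)I(t,x')\,dt,\\
I(t,x')=\int e^{ix'\cdot\eta}m^\alpha\prod_{j=2}^d\psi(\eta_j/\ell^{a_j})\,d\eta .
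\end{gather*}
Consider the disjoint sets
\[
X_R=\{x':\ R\le x_2<2R,\ \ |x_j|\le R\ (3\le j\le k),\ \ |x_j|\le\ell^{-a_j}\ (j>k)\}.
\]
We claim that, if $L$ is large and $\ell_0$ is small, then for $x'\in X_R$ and $t\in[\ell,2\ell]$
\begin{equation}\label{inner}
|I|\sim I_0:=R^{-\alpha}|X_R|^{-1},\qquad|\partial_tI|\lesssim I_0 .
\end{equation}

Substitute $\eta_j=\zeta_j/R$, $x_j=Ry_j$ for $j\le k$, and $\eta_j=\ell^{a_j}\zeta_j$, $x_j=\ell^{-a_j}y_j$ for $j>k$. Then $1\le y_2\le2$ and $|y_j|\le1$ for $j\ge3$. Up to a constant, $I/I_0$ equals
\[
\int e^{iy\cdot\zeta}R^\alpha m^\alpha\prod_{j=2}^k\psi\Big(\frac{\zeta_j}{R\ell^{a_j}}\Big)\prod_{j>k}\psi(\zeta_j)\,d\zeta .
\]
Let $\bar\zeta=(\zeta_2,\dots,\zeta_k)$. On the support we have $|\bar\zeta|\lesssim R\ell^{a_2}$. So, by \eqref{symbol}, the $n$-th $\zeta_2$-derivative of the amplitude is $O(|\bar\zeta|^{\alpha-n})$ for $|\bar\zeta|\ge1$, and the same holds after one differentiation in $t$. Integration by parts in $\zeta_2$ shows that the portion $|\bar\zeta|\gtrsim T$, cut off smoothly, contributes $O(1/T)$ uniformly. This gives the upper bounds in \eqref{inner}.

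For the lower bound, note that $R\ell^{a_j}\ge L$ for $j\le k$ and $R\ell^{a_j}\le1/L$ for $j>k$. As $L\to\infty$, the amplitude therefore converges, uniformly on bounded sets and in the remaining parameters, to
\[
\chi(\gamma(t))\,\langle\bar A(t)\bar\zeta,\bar\zeta\rangle^{\alpha/2}\prod_{j>k}\psi(\zeta_j),
\]
where $\bar A(t)$ is the corresponding principal block of $A(t,0)$. Away from the origin, the Fourier transform of $|\bar\zeta|^\alpha$ on $\R^{k-1}$ is a nonzero multiple of $|\bar y|^{-\alpha-k+1}$, since $0<\alpha<2$. Also $\widehat\psi\ne0$ on $[-1,1]$. So the limit of the integral is bounded away from zero, which proves \eqref{inner}.

For $x'\in X_R$ and $t\in[\ell,2\ell]$ we have $|x\cdot\gamma''(t)|\gtrsim R\ell^{a_2-2}$. Indeed, relative to the term $j=2$, the terms $3\le j\le k$ are $O(\ell)$ and the terms $j>k$ are $O(1/L)$. Plancherel's theorem in $x_1$ and van der Corput's lemma now give
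\[
\|S^\alpha f(\cdot,x')\|_2\sim\ell^{\frac12}I_0,\qquad\|S^\alpha f(\cdot,x')\|_\infty\lesssim(R\ell^{a_2-2})^{-\frac12}I_0 .
\]
By H\"older's inequality,
\[
\|S^\alpha f(\cdot,x')\|_{p'}\gtrsim\ell^{\frac1p}(R\ell^{a_2})^{\frac12-\frac1p}I_0 .
\]
We integrate the $p'$-th power over $X_R$, sum in $R$, and divide by $\|f\|_{p'}^{p'}$. Since $\|S^\alpha\|_{p\to p}=\|S^\alpha\|_{p'\to p'}$, the proposition follows.
\end{proof}

Suppose that \eqref{BR} holds. For $1/a_{k+1}<u<1/a_k$, take $\ell=R^{-u}$ and let $R\to\infty$. A single term of Proposition \ref{lower} shows that $\alpha$ is at least the expression in braces in \eqref{index}. By continuity in $u$ we get $\alpha\ge\alpha_\mba(p)$. This completes the proof of Theorem \ref{finite}.

Finally let $\mba=(1,\dots,d)$ and $\alpha=\alpha_\circ(p)>0$. The terms in Proposition \ref{lower} are the $p'$-th powers of
\[
R^{\frac12-\frac kp-\alpha}\,\ell^{\,1-p_k/p}.
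\]
If $p=p_k$ with $3\le k<d$, each term equals $1$, and their number tends to infinity as $\ell\to0$. If $p\ge p_d$, we take $k=d$; then for fixed $\ell$ there are infinitely many equal terms. In both cases \eqref{BR} fails. This completes the proof of Theorem \ref{main}.

\end{document}
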